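# Minimality of the Cut Locus for the Aviles–Giga Fold Energy via Optimal Transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every bounded convex planar domain the distance to the boundary minimizes the Aviles–Giga fold energy among solutions of the eikonal equation with $BV$ gradient and the same boundary data. This settles the sharp-interface form of a conjecture going back to Aviles–Giga and Jin–Kohn. Among positive solutions the conclusion holds on every bounded open set. The proof moves the Monge–Ampère measure of the cut locus back to the boundary along transport rays, and the mass delivered gives the first variation of the energy. Two examples show that the second result needs both positivity and the cubic exponent.

## 1 Introduction

Let $\Omega\subset\mathbb R^2$ be bounded and open. The problem $|\nabla u|=1$ in $\Omega$, $u=0$ on $\partial\Omega$, has infinitely many Lipschitz solutions. One of them is the distance $d_\Omega$ from the complement of $\Omega$, whose graph is folded along the cut locus of the boundary. If $\nabla u$ has bounded variation, with jump set $J_u$ and traces $\nabla u^\pm$, the *fold energy* of $u$ is
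$$E(u;\Omega)=\int_{J_u\cap\Omega}|\nabla u^+-\nabla u^-|^3\,d\mathcal H^1 .$$

Up to a constant, $E$ is the limit on this class of the Aviles–Giga functionals
$$\int_\Omega \varepsilon|D^2u|^2+\varepsilon^{-1}(1-|\nabla u|^2)^2$$
[1, 5, 7, 12, 18]. These arise in models of liquid crystals [3] and thin-film blisters [17]. A basic question, raised in [4, 17], is whether the energy favours the distance function. Jin and Kohn [12] suggested that $d_\Omega$ minimizes $E$ whenever $\Omega$ is convex; see also [10].

The known results concern other energies or special domains. Aviles and Giga [4] treated convex domains with a linear cost in place of the cubic one. The calibrations of [12] prove minimality when the cut locus is a segment. Marconi [15] showed that minimizers of the Aviles–Giga functionals converge to $d_\Omega$ on ellipses and stadiums. Discs and nearly circular domains are studied in [11, 14]. Without convexity, Ignat and Merlet [10] showed that $d_\Omega$ need not be a minimizer. To our knowledge, the general convex case has remained open.

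In this paper we prove the following.

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be bounded, open and convex. Let $u$ be Lipschitz, with $|\nabla u|=1$ a.e. and $\nabla u\in BV(\Omega)$. Suppose that on $\partial\Omega$ we have $u=0$ and the trace of $\nabla u$ is the inner unit normal. Then $E(u;\Omega)\ge E(d_\Omega;\Omega)$.*

Our approach is related to an idea of Facca, Berti, Fassò and Putti [9]. They regard a distance function as a Kantorovich potential whose transport rays end on the cut locus, and they solve the Monge–Kantorovich equations ray by ray (see [6] for the distance from a boundary). We also move mass along these rays, with a different transported measure: the volume is replaced by a signed measure on the cut locus itself.

The mass that reaches the boundary then measures how the energy of the cut locus responds to a motion of the boundary. We move the boundary through the level sets of a competitor $u$. The main estimate says that the energy of the cut locus never falls faster than $u$ spends its own fold energy.

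Section 2 expresses the energy of a cut locus through Delaunay triangulations. Section 3 sets up the transport and computes the first variation. Section 4 proves the sharp estimate along one fold. Section 5 proves a more general version of Theorem 1 and discusses two examples.

## 2 The cut locus of a planar domain

For an open set $U$, let $\mathrm{Eik}(U)$ be the set of locally Lipschitz functions with $|\nabla u|=1$ a.e. and $\nabla u\in BV_{\rm loc}(U)$. We identify $\mathbb R^2$ with $\mathbb C$ and write $D$ for the unit disc.

**Lemma 1** (Lower semicontinuity [1, 5]). *If $u_j,u\in\mathrm{Eik}(U)$ and $u_j\to u$ locally uniformly, then $E(u;U)\le\liminf_j E(u_j;U)$.*

The cited results assume $L^1$ convergence of the gradients. This holds locally, because the gradients converge weakly and all have unit length.

### 2.1 Delaunay triangulations

A triangulation of a finite set $Y$ is *Delaunay* if no open circumdisc contains a point of $Y$. Its edges are dual to the Voronoi edges, which form the cut locus of $Y$. We refer to [8] for the standard facts.

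For a triangle $T$, let $x_T$ be its circumcentre, $R_T$ its circumradius, and $\gamma_{T,e}$ the angle opposite the side $e$. Set
$$f(T)=|T|/R_T,\qquad \alpha_T=|T|/R_T^2 .$$

**Lemma 2** (Properties of $f$).

1. *$2f(T)=\sum_e|e|\cos\gamma_{T,e}$.*
2. *Subdividing $T$ by joining one of its points to its vertices does not decrease the sum of $f$.*
3. *If $p_1p_2p_3p_4$ is a convex quadrilateral whose angles at $p_2$ and $p_4$ sum to at most $\pi$, then*
$$f(p_1p_2p_3)+f(p_3p_4p_1)\ge f(p_4p_1p_2)+f(p_2p_3p_4).$$

*Proof.* For (1), add the signed areas of the three triangles with apex $x_T$.

For (2), let $e_1,e_2,e_3\in\mathbb C$ be the oriented sides. Since they sum to zero,
$$\sum_j\frac{\bar e_j^{\,2}}{e_j}=\frac{(\bar e_1e_2-\bar e_2e_1)^2}{e_1e_2(e_1+e_2)} .$$
The right side has modulus $4f(T)$, and the left side is additive under subdivision. The triangle inequality gives (2).

For (3), let the diagonals meet at $o$ with angle $\vartheta$, and let $\hat p_i$ be the angle at $p_i$. Then $f(p_{i-1}p_ip_{i+1})=\sin\vartheta\,|p_i-o|\sin\hat p_i$. Splitting $\hat p_i$ by the diagonal gives
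$$|p_i-o|\sin\hat p_i=\sum_{e\ni p_i}h_e\cos\angle(p_i,e').$$
Here $h_e$ is the distance from $o$ to the line of the side $e$, and $\angle(p_i,e')$ is the angle under which $p_i$ sees the opposite side $e'$. Each side has one even and one odd endpoint. The even one lies on or outside the circle through the other three vertices, so it sees $e'$ under an angle no larger than the odd one does. Summing over the sides proves (3). ∎

Comparing functionals under edge flips, as in (3), is a classical method; see [16].

### 2.2 Level sets and their samples

Let $K$ be bounded and open, and let $z\in K$. The concave function
$$x\mapsto \operatorname{dist}(x,\partial K)^2-|x-z|^2 \tag{1}$$
has a positive maximum, attained only in $K$. If $x$ is a maximizer, then $2x$ is a subgradient at $z$ of the convex function obtained by adding $|z|^2$ to the maximum value. Hence the maximizer $x(z)$ is unique for a.e. $z$.

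**Definition 1.** We set
$$R_K(z)=d_K(x(z)),\qquad I(K)=\int_K\frac{dz}{R_K(z)},\qquad V(K)=8I(K)-4\mathcal H^1(\partial K).$$

Geometrically, $R_K(z)$ is the radius of the maximal disc whose contact points contain $z$ in their convex hull, as in the stratification of [13].

We call $v\in C^\infty(\mathbb R^2)$ *admissible* if:

- $v\to-\infty$ at infinity;
- $r:=|\nabla v|\le1$ and $|D^2v|\le M$;
- $v$ has finitely many critical points, all nondegenerate and on distinct levels.

Write $K_t=\{v>t\}$. For a regular value $t$, a *sample of mesh $h$* is a finite set $Y\subset\partial K_t$ that divides $\partial K_t$ into arcs of length at most $h$. The constants in $O(h)$ depend on $v$ and are uniform on compact intervals of regular values.

**Lemma 3** (Properties of samples). *Let $K=K_t$ with $t$ regular, and let $h$ be small.*

1. *The chords between consecutive points of $Y$ belong to every Delaunay triangulation, and the angles opposite them are acute. They bound a polygonal region $P$. Every Delaunay triangle satisfies $R_T\ge r(z)/(5M)$ for all $z$ in its closed circumdisc.*
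2. *As $h\to0$, $I_Y:=\sum_{T\subset P}f(T)\to I(K)$ and $V_Y:=8I_Y-4\operatorname{Per}(P)\to V(K)$. Moreover $R_K\ge r/(5M)$ a.e.*
3. *$E(d_K;K)\le V(K)$.*
4. *$I(K\setminus\{q\})\ge I(K)$ for every $q\in K$.*

We call the chords in (1) *sides*, and the other edges in $P$ *inner edges*.

*Proof.* (1) Near a side, $\partial K$ is a graph of small slope. The closed disc with that side as diameter therefore contains no other point of $Y$. This gives the first assertions.

The function $v(x_T+R_Te^{i\varphi})$ takes the value $t$ three times, so its derivative has three zeros. That derivative equals $R_T[\nabla v(x_T)\cdot ie^{i\varphi}+\eta(\varphi)]$, where $|\eta|\le MR_T$ and $|\eta'|\le2MR_T$. It would have only two zeros if $r(x_T)>4MR_T$. Hence $r\le5MR_T$ on the disc.

(2) Let $z=\sum w_ia_i$ be a convex combination of the vertices of a Delaunay triangle $T$. We have $\operatorname{dist}(x,Y)^2\le\sum w_i|x-a_i|^2$, with equality at $x_T$. So $x_T$ maximizes $\operatorname{dist}(x,Y)^2-|x-z|^2$. These concave functions converge locally uniformly to the function in Eq. (1). Thus $x_T\to x(z)$ and $R_T\to R_K(z)$ for a.e. $z\in K$. By statement (1) the radii are bounded below, and bounded convergence applies.

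(3) Consider a point of the Voronoi edge dual to $e$ from which $e$ is seen under the angle $2\omega$. There the gradient of $\operatorname{dist}(\cdot,Y)$ jumps by $2\sin\omega$, and the length element is $|e|\,d\omega/(2\sin^2\omega)$. The dual of an inner edge $e=T\cap T'$ therefore has energy $4|e|(\cos\gamma_{T,e}+\cos\gamma_{T',e})$. By Lemma 2(1), these energies sum to $V_Y+O(h^2)$.

Fix $U\Subset K$. Each side meets only the Voronoi cells of its two endpoints. So a segment from $x\in U$ to a nearest point $a\in Y$ stays in $P$. In the directions entering $P$, the cell of $a$ is bounded by duals of inner edges and of the two sides at $a$. The dual of a side $e$ has energy $O(|e|^3)$ in $U$. Hence $E(\operatorname{dist}(\cdot,Y);U)\le V_Y+o(1)$. Apply Lemma 1 and let $U$ increase to $K$.

(4) Insert $q$ by subdivision. Then flip inner edges that are not locally Delaunay until none remains. The result is a Delaunay triangulation of $Y\cup\{q\}$ restricted to $P$ [8], because for small $h$ the sides remain Delaunay edges. By Lemma 2, the sum of $f$ has not decreased. Triangles with vertex $q$ have circumradius at least $d_K(q)/2$. The argument for (2) therefore shows that the new sum converges to $I(K\setminus\{q\})$. ∎

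**Lemma 4** (Critical levels). *At a critical value $t_*$ of an admissible function,*
$$\lim_{t\uparrow t_*}V(K_t)\le\lim_{t\downarrow t_*}V(K_t),$$
*where $V(\emptyset)=0$.*

*Proof.* Let $q$ be the critical point. By the Morse lemma, the level sets have length $O(\rho)$ in $B_\rho(q)$, uniformly in $t$. So their total length is continuous at $t_*$.

Unless $q$ is a local minimum, $d_{K_t}\to d_{K_{t_*}}$ uniformly from both sides. If $q$ is a local minimum, the limit from the left is $d_{K'}$, where $K'=K_{t_*}\cup\{q\}$ is a smooth domain. In every case the maximizers of (1) converge for a.e. $z$. Moreover $1/R_{K_t}\le5M/r$, which is locally integrable. Hence $I(K_t)$ converges to the value of $I$ on the limiting domain.

At a local minimum we also need $I(K')\le I(K'\setminus\{q\})$. The proof of Lemma 3(4) gives this, since it uses only that $r>0$ on the sampled boundary. ∎

## 3 Monge–Kantorovich equations with source on the cut locus

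Fix a fine sample $Y$ and a Delaunay triangulation. Orient $\partial P$ with $P$ on its left.

At $a\in Y$, let $\varphi_0<\dots<\varphi_{N+1}$ be the directions of the edges in $P$, from the forward side to the backward side. Let $T_j$ be the triangle between $\varphi_j$ and $\varphi_{j+1}$. Put $\xi(\theta)=ie^{i\theta}$ and define $\theta_j$ by
$$x_{T_j}=a+R_{T_j}\xi(\theta_j),\qquad 0<\varphi_j-\theta_j<\varphi_{j+1}-\theta_j<\pi .$$
By the tangent–chord theorem, the other two angles of $T_j$ are $\varphi_j-\theta_j$ and $\pi-(\varphi_{j+1}-\theta_j)$. The Delaunay property therefore gives $\theta_0\le\dots\le\theta_N$. For $\theta\in[\theta_{j-1},\theta_j]$, the transport ray from $a$ with direction $\xi(\theta)$ ends on the dual of the $j$-th edge.

Let $A_a^\pm$ be the angles opposite the forward and backward sides, and let $h_a$ be the sum of the lengths of these sides. Let $\kappa_a=\pi-(\varphi_{N+1}-\varphi_0)$ be the turning angle. Then
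$$\theta_0=\varphi_0-A_a^+,\qquad\theta_N=\varphi_{N+1}-\pi+A_a^-,\qquad\theta_N-\theta_0=A^+_a+A^-_a-\kappa_a. \tag{2}$$
Lemma 3(1) and Taylor's formula give, with an absolute constant $C$,
$$A_a^++A_a^-+|\kappa_a|\le CMh_a/r(a). \tag{3}$$
In particular, all these rays make an angle $O(h)$ with the inner normal at $a$.

**Definition 2.** The signed measure $\pi_a$ on the ray directions at $a$ is given by
$$\langle\pi_a,\zeta\rangle=\frac13\sum_{j=0}^N\alpha_{T_j}\,\zeta(\xi(\theta_j))-\sum_{j=1}^N\int_{\theta_{j-1}}^{\theta_j}\zeta(\xi(\theta))\sin^2(\varphi_j-\theta)\,d\theta .$$
We set $m_a=\langle\pi_a,1\rangle$ and $g_a=12\kappa_a-24m_a$.

Replacing each direction by the endpoint $x$ of its ray gives a signed transport plan $\Pi$ on pairs $(a,x)$. Its first marginal $\Pi_1$ has mass $m_a$ at $a$. Its second marginal $\Pi_2$ lies on the cut locus. As in [9], integration along each ray shows that the signed transport density $\mu=\int\mathcal H^1|_{[a,x]}\,d\Pi$ solves
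$$-\operatorname{div}\big(\mu\,\nabla\operatorname{dist}(\cdot,Y)\big)=\Pi_2-\Pi_1 .$$
The next proof identifies $\Pi_2$ as the Monge–Ampère measure, that is, the oriented area swept by the supergradients of the distance.

For a Delaunay triangle $T$, the map $z\mapsto(x_T-z)/R_T$ sends $T$ to a triangle inscribed in $D$. Its area is $\alpha_T$, and its vertices are the three ray directions. Its complement in $D$ consists of circular segments $S_{T,e}$ of half-angles $\gamma_{T,e}$.

**Lemma 5** (Mass balance). *Let $P'$ be $P$, or a polygon cut off from $P$ by an inner edge. Define $\pi'_a$ using only the triangles and inner edges of $P'$. For every affine function $\zeta$,*
$$\sum_a\langle\pi'_a,\zeta\rangle=\chi(P')\int_D\zeta-\sum_{e\subset\partial P'}\int_{S_{T,e}}\zeta ,$$
*where $\chi$ is the Euler characteristic and $T\subset P'$ is adjacent to $e$. In particular, $\sum_{a\in Y}g_a=O(h^2)$.*

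*Proof.* The three terms belonging to a triangle $T$ sum to $\int_D\zeta-\sum_e\int_{S_{T,e}}\zeta$.

For an inner edge $e=T\cap T'$, consider the strip $D\setminus(S_{T,e}\cup S_{T',e})$. It is swept by the parallel chords that join the two ray directions arriving at a point of the dual edge. These chords have length $2\sin\omega$ and move with speed $\sin\omega$, where $\omega=\varphi_j-\theta$. So the two terms belonging to $e$ sum to minus the integral of $\zeta$ over the strip.

Add all the terms. The segments of inner edges cancel. The number of triangles minus the number of inner edges is $\chi(P')$, because all vertices lie on $\partial P'$.

For $\zeta=1$ we obtain $\sum m_a=\pi\chi(P)+O(h^2)$. Since $\sum\kappa_a=2\pi\chi(P)$, the last claim follows. ∎

**Lemma 6** (First variation). *Move $Y$ by the flow of $\nabla v/r^2$ over a compact interval of regular values, and put $\delta=1/r-1\ge0$. Then $V_Y$ is Lipschitz in $t$, and for a.e. $t$*
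$$-\frac{d}{dt}V_Y=\sum_{a\in Y}\delta(a)\,g_a+O(h^2). \tag{4}$$
*Moreover, with an absolute constant $C$,*
$$g_a\le CMh_a/r(a). \tag{5}$$

*Proof.* We first compute the gradient of $f(T_j)$ with respect to $a$. Rotate so that $\theta_j=0$. Write $\omega_1<\omega_2$ for the two edge directions and set $A=\omega_2-\omega_1$.

The two edges have lengths $2R\sin\omega_i$. The altitude from $a$ has length $2R\sin\omega_1\sin\omega_2$ and direction $-ie^{i(\omega_1+\omega_2)}$. Also
$$\alpha_{T_j}=2\sin\omega_1\sin\omega_2\sin A. \tag{6}$$
Logarithmic differentiation of $f=4|T|^2/|e_1e_2e_3|$ gives
$$\begin{aligned}\nabla_af&=\sin A\,\big[2ie^{i(\omega_1+\omega_2)}+\sin\omega_2\,e^{i\omega_1}+\sin\omega_1\,e^{i\omega_2}\big]\\&=i\alpha_{T_j}+\big[\tfrac12\cos2\omega+i\sin2\omega\big]_{\omega_1}^{\omega_2}.\end{aligned}$$

Define $W(\varphi,\theta)=e^{i\theta}(\frac32+\frac12\cos2\omega+i\sin2\omega)$, where $\omega=\varphi-\theta$. In the original coordinates,
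$$\nabla_af(T_j)=\alpha_{T_j}\xi(\theta_j)+W(\varphi_{j+1},\theta_j)-W(\varphi_j,\theta_j),\qquad\partial_\theta W=3\sin^2\omega\;\xi(\theta).$$
By (2), we have $W(\varphi_0,\theta_0)=2e^{i\varphi_0}+O(h_a^3)$ and $W(\varphi_{N+1},\theta_N)=-2e^{i\varphi_{N+1}}+O(h_a^3)$. Summing over $j$ yields
$$\nabla_aI_Y=3\langle\pi_a,\mathrm{id}\rangle+2\nabla_a\operatorname{Per}(P)+O(h_a^3),$$
and hence
$$\nabla_aV_Y=24\langle\pi_a,\mathrm{id}\rangle+12\nabla_a\operatorname{Per}(P)+O(h_a^3).$$

The argument of Lemma 3(2) shows that $V_Y$ is continuous in $t$. At each time it agrees with one of finitely many smooth functions, one for each triangulation. It is therefore Lipschitz, and for a.e. $t$ we may differentiate with the triangulation fixed.

The point $a$ moves along the inner normal with speed $1+\delta(a)$. The normal component of $\nabla_a\operatorname{Per}(P)$ is $-\kappa_a+O(h_a^3)$, and that of each ray direction is $1+O(h^2)$. The total variations of the measures $\pi_a$ have a bounded sum, by (2), (3) and the lower bound on $R_T$. Thus
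$$-\frac d{dt}V_Y=\sum_a(1+\delta(a))g_a+O(h^2),$$
and Lemma 5 gives (4).

Finally, $g_a\le12\kappa_a+24(\theta_N-\theta_0)$, so (5) follows from (2) and (3). ∎

## 4 The estimate along a fold

In this section $0<\beta<\pi/2$, $k=\cos\beta$ and $s=\sin\beta$. We begin with a one-dimensional inequality.

**Lemma 7.** *Let $\omega:[-\beta,\beta]\to\mathbb R$ have slope $1$, apart from finitely many jumps at points $c_1\le\dots\le c_n$. Suppose the $j$-th jump goes from $\omega_j^-$ to $\omega_j^+$, with $0\le\omega_j^+\le\omega_j^-\le\pi$, and put $A_j=\omega_j^--\omega_j^+$. Then*
$$G:=-12\int_{-\beta}^\beta(\cos c-k)\cos2\omega\,dc-16\sum_j(\cos c_j-k)\sin\omega_j^-\sin\omega_j^+\sin A_j\le8s^3 .$$

*Proof.* Define
$$F(c)=\sin c-k^3\tan c,\qquad B(c)=\cos c-\frac{3k}2+\frac{k^3}{2\cos^2c}.$$
On $[-\beta,\beta]$ we have
$$F'\ge0,\quad F(\pm\beta)=\pm s^3,\quad B'=-F'\tan c,\quad B(\pm\beta)=0,\quad B+\tfrac12F'=\tfrac32(\cos c-k),$$
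and $0\le B\le\cos c-k$. For $c\ge0$,
$$(B^2+F^2)'=2kF'\tan c\,\Big(\frac32-k^2-\frac{k^2}{2\cos^2c}\Big)\ge0 .$$
By symmetry, it follows that
$$B^2\le(s^3+F)(s^3-F). \tag{7}$$

The function $\psi=\omega-\pi/2-c$ is a nonincreasing step function. Between its jumps,
$$-\tfrac32(\cos c-k)\cos2\omega=\tfrac12F'-F'\sin^2\psi+\frac d{dc}\big[B\cos c\,\sin(2\psi+c)\big].$$
The integral of the last term is
$$2\sum_jB(c_j)\sin A_j\,\big(\sin\omega_j^-\sin\omega_j^+-\sin\psi_j^-\sin\psi_j^+\big).$$
Since $B\le\cos c-k$, we obtain $G/8\le s^3-\mathcal D$, where
$$\mathcal D=\int_{-\beta}^\beta\sin^2\psi\,dF+2\sum_jB(c_j)\sin A_j\sin\psi_j^-\sin\psi_j^+ .$$

We prove $\mathcal D\ge0$ by induction on $n$. For $n=0$ it is clear. For $n=1$ it follows from (7), because, with $F$ and $B$ evaluated at $c_1$,
$$\mathcal D\ge(s^3+F)\sin^2\psi_1^-+(s^3-F)\sin^2\psi_1^+-2B\,|\sin\psi_1^-\sin\psi_1^+| .$$

Let $n\ge2$. By monotonicity, $\psi_1^+\ge0$ or $\psi_n^-\le0$. The reflection $(c,\psi)\mapsto(-c,-\psi)$ exchanges these cases, so assume the first. Remove the first jump by extending the value $\psi_1^+$ to the left. This lowers $\mathcal D$ by
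$$\sin A_1\,\big[\sin\psi_1^-\,Z(\psi_1^+)+\sin\psi_1^+\,Z(\psi_1^-)\big],$$
where
$$Z(y)=(s^3+F(c_1))\cos y+B(c_1)\sin y=\int_{-\beta}^{c_1}\frac{\cos(y+c)}{\cos c}\,dF(c).$$
Both $\psi_1^\pm$ lie in $[0,\pi/2-c_1]$, where $\sin y$ and $Z(y)$ are nonnegative. So the removal does not increase $\mathcal D$, and the induction is complete. ∎

A *rounded fold of angle $\beta$* is a smooth function which, in suitable orthonormal coordinates, has the form $w=kx_1+H(x_2)$. We require that $H''\ne0$ exactly on a bounded open interval, and that $H'$ takes the two values $\pm s$ outside it. The fold is a *ridge* if $H''\le0$ and a *valley* if $H''\ge0$. If $\nabla w$ makes the angle $c$ with the $x_1$-axis, then
$$\frac1{|\nabla w|}-1=\frac{\cos c-k}{k}. \tag{8}$$
The corresponding sharp fold has energy $8s^3/k$ per unit height.

**Lemma 8** (Sharp bound along a fold). *Let admissible functions $v_j$, with a common $M$, converge in $C^2_{\rm loc}$ to a rounded fold $w$. Let arcs $\Gamma_j$ of regular level sets of $v_j$ converge to a compact arc $\Gamma$ of $\{w=t\}$ that contains the curved part of this level set. Then, uniformly over samples and Delaunay triangulations,*
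$$\limsup_{j\to\infty}\ \limsup_{h\to0}\sum_{a\in Y\cap\Gamma_j}\delta(a)g_a\le\frac{8s^3}k .$$

*Proof.* By a diagonal argument, we may consider samples $Y_j$ so fine that all the errors $O(h)$ tend to zero. On bounded sets $r\ge k/2$ for large $j$. Thus (3), (5) and the lower bound on $R_T$ are uniform there.

*Ridges.* The set $\{w>t\}$ is a convex wedge with a rounded tip, opening in the direction of increasing $x_1$. For large $X$, every point of the cross-section $\{x_1=X\}$ has its nearest boundary points on the two straight branches, well beyond $\Gamma$. Along this cross-section the nearest point of $Y_j$ must pass from one branch to the other. Hence some inner edge $e$ joins the branches. It cuts off a polygon $P'$ of bounded size, with $\chi(P')=1$, that contains $Y_j\cap\Gamma_j$.

Let $T\subset P'$ be adjacent to $e$. The ray directions at the ends of $e$ tend to $(k,\pm s)$. Since $k>0$, the edge $e$ separates $x_T$ from $T$, so $\gamma_{T,e}$ is obtuse. Therefore $S_{T,e}$ tends to $\{y\in D:y_1<k\}$.

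Take $\zeta(y)=(y_1-k)/k$. By (8), $\delta(a)=\zeta(\xi)+o(1)$ for every ray direction $\xi$ at a vertex $a$ of $P'$. Both quantities tend to zero outside $\Gamma_j$. The sums of the $|\kappa_a|$ and of the total variations of the $\pi_a'$ are bounded. Lemma 5 now gives
$$\begin{aligned}\sum_{a\in Y_j\cap\Gamma_j}\delta(a)g_a\ \longrightarrow\ &12\int_{-\beta}^\beta\frac{\cos c-k}k\,dc-24\int_{D\cap\{y_1>k\}}\zeta\\&=\frac{24}k\Big[(s-k\beta)-\Big(\frac23s^3-k(\beta-ks)\Big)\Big]=\frac{8s^3}k .\end{aligned}$$

*Valleys.* Fix $\eta>0$. Choose a compact subarc $\Gamma'$ on which $H''>0$ and outside which the quantity in (8) is less than $\eta$. Let $\Gamma_j'$ be the corresponding subarc of $\Gamma_j$. By (5), the rest of $\Gamma_j$ contributes at most $C\eta+o(1)$. On $\Gamma'_j$ we have $\kappa_a<0$, so $N\ge1$ at each vertex.

We claim that the circumradii of the triangles of $P$ with a vertex on $\Gamma_j'$ tend uniformly to infinity. Otherwise some of their circumdiscs converge to a disc of radius $R\in(0,\infty)$, tangent to $\Gamma'$ from the side of $\{w>t\}$. Since $\{w\le t\}$ is convex, this disc meets the level set in one point only, and all three vertices converge to that point. By Rolle's theorem, the second derivative of $w$ along the limit circle vanishes there. But it equals $D^2w(\mathbf t,\mathbf t)+|\nabla w|/R>0$, where $\mathbf t$ is the unit tangent. This proves the claim, and therefore
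$$\sum_{a\in Y_j\cap\Gamma_j'}(A_a^++A_a^-)\to0. \tag{9}$$

Traverse the vertices of $\Gamma_j'$ in the forward direction. At each vertex let $\theta$ decrease from $\theta_N$ to $\theta_0$. Let $c$ be the accumulated angle, and put $\omega=\varphi_i-\theta$ while $\theta\in[\theta_{i-1},\theta_i]$. By (2), (8) and (9), we can choose the origin of $c$ so that $c\in(-\beta,\beta)$ and $k\delta(a)=\cos c-k+o(1)$.

The function $\omega(c)$ has slope $1$ and takes values in $(0,\pi)$. It has jumps of two kinds.

- At a triangle $T_i$ with $1\le i\le N-1$, it drops from $\varphi_{i+1}-\theta_i$ to $\varphi_i-\theta_i$.
- On passing from $a$ to the next vertex $a'$, it drops from $\pi-\hat a'$ to $\hat a$. Here $\hat a$ and $\hat a'$ are the base angles of the triangle on the side $aa'$.

In both cases (6) and the law of sines give $\alpha_T=2\sin\omega^-\sin\omega^+\sin(\omega^--\omega^+)$. Distinct jumps correspond to distinct pairs $(a,T)$. The sizes of the jumps sum to at most $2\pi$, so the corresponding $\alpha_T$ have a bounded sum.

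By (2) and Definition 2,
$$g_a=-12\int_{\theta_0}^{\theta_N}\cos2\omega\,d\theta-8\sum_{i=0}^N\alpha_{T_i}+12(A^+_a+A^-_a).$$
Multiply by $\delta(a)$ and sum over $\Gamma_j'$. Discard the nonpositive triangle terms that do not correspond to jumps. Then extend $\omega$ with slope $1$ to $[-\beta,\beta]$, at a cost of at most $C\eta+o(1)$. Lemma 7 and (9) bound the result by $8s^3/k+C\eta+o(1)$. Since $\eta$ is arbitrary, the lemma follows. ∎

## 5 Variational characterization of the cut locus

We can now prove a more general version of Theorem 1. It assumes nothing about the shape or regularity of the domain.

**Theorem 2.** *Let $\Omega\subset\mathbb R^2$ be bounded and open. Let $u\in C(\overline\Omega)\cap\mathrm{Eik}(\Omega)$, with $u=0$ on $\partial\Omega$ and $u>0$ in $\Omega$. Then $E(u;\Omega)\ge E(d_\Omega;\Omega)$.*

*Proof.* Extend $u$ by $-\operatorname{dist}(\cdot,\Omega)$ to a $1$-Lipschitz function on $\mathbb R^2$. Fix a small $t_0>0$. Put $Q=\{u\ge t_0/4\}\Subset\Omega$ and $J=J_u\cap Q$.

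*Step 1: mollification.* We approximate $u$ by convolution, as is done in the upper bounds of [7, 18]. Let $u_\varepsilon=u*\rho_\varepsilon$, where $\rho$ is a smooth radial mollifier that is positive exactly on $D$, and $\varepsilon\to0$ along a sequence. Then $|\nabla u_\varepsilon|\le1$ and $|D^2u_\varepsilon|\le C/\varepsilon$.

Set $b_\varepsilon=(1-|\nabla u_\varepsilon|)/\varepsilon$ and $o_\varepsilon(x)=\varepsilon^{-1}|D^2u|(B_\varepsilon(x))$. Since $|\nabla u|=1$, the quantity $1-|\nabla u_\varepsilon|^2$ is the variance of $\nabla u$ under $\rho_\varepsilon$. The Sobolev–Poincaré inequality therefore gives, on $Q$,
$$\varepsilon b_\varepsilon\le C\min(1,o_\varepsilon^2)\le Co_\varepsilon\min(1,o_\varepsilon).$$

For $|D^2u|$-a.e. point outside $J_u$ we have $o_\varepsilon\to0$. Indeed, the set where this fails is $\sigma$-finite for $\mathcal H^1$, and the diffuse part of a $BV$ derivative vanishes on such sets [2, Section 3.9].

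Let $J'\subset J$ be compact, possibly empty, with closed $\varepsilon$-neighbourhood $J'_\varepsilon$. Fubini's theorem and dominated convergence give
$$\limsup_{\varepsilon\to0}\int_{Q\setminus J'_\varepsilon}b_\varepsilon\le C\,|D^2u|(J\setminus J'). \tag{10}$$

*Step 2: a small Lorentz transformation.* This step removes horizontal folds and controls the region where the gradient is small. For small $p\in\mathbb R^2$, apply to the graph of $u_\varepsilon$ the Lorentz boost of velocity $p$ for the form $|x|^2-t^2$. The image is the graph of a smooth function $v_\varepsilon$ with
$$v_\varepsilon(X_\varepsilon(x))=\frac{u_\varepsilon(x)-p\cdot x}{\sqrt{1-|p|^2}},\qquad\nabla v_\varepsilon(X_\varepsilon(x))=\Phi_p(\nabla u_\varepsilon(x)).$$
Here $X_\varepsilon$ is a diffeomorphism with $DX_\varepsilon=\mathrm{Id}+O(|p|)$. The map $\Phi_p$ is a projective automorphism of $\overline D$ with $\Phi_p(p)=0$, and it is $O(|p|)$-close to the identity in $C^1$.

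Thus $|D^2v_\varepsilon|\le C/\varepsilon$. At corresponding points, $r=|\nabla v_\varepsilon|$ is comparable to $|\nabla u_\varepsilon-p|$, and $1-r$ is comparable to $\varepsilon b_\varepsilon$.

Almost every small $p$ has the following three properties.

(a) Every $v_\varepsilon$ is admissible. Nondegeneracy follows from Sard's theorem. Two critical values of $u_\varepsilon-p\cdot x$ coincide only for a null set of $p$, because their gradients in $p$ differ.

(b) For $\mathcal H^1$-a.e. $x\in J$, the point $p$ is not on the chord $[\nabla u^-(x),\nabla u^+(x)]$. This follows from Fubini's theorem.

(c) Along a subsequence, $\int_Qb_\varepsilon|\nabla u_\varepsilon-p|^{-3/2}\,dx\le C_p<\infty$. To see this, integrate in $p$, use (10) with $J'=\emptyset$, and apply Fatou's lemma.

Fix such a $p$ and such a subsequence. Put $\tau=(u-p\cdot x)/\sqrt{1-|p|^2}$.

*Step 3: the folds.* At $x\in J$, the functions $(u(x+\varepsilon y)-u(x))/\varepsilon$ converge locally uniformly to a sharp fold with gradients $\nabla u^\pm(x)$. The rescaled $u_\varepsilon$ converge smoothly to its mollification.

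Boosts are linear, so the corresponding rescalings of $v_\varepsilon$ converge in $C^2_{\rm loc}$ to the boosted profile. By (b), for a.e. $x$ this is a rounded fold with some angle $\beta(x)\in(0,\pi/2)$.

Let $\Lambda=8\sin^3\beta/\cos\beta$, and let $\lambda>0$ be the absolute value of the tangential derivative of $\tau$ along $J$. The boost changes both the length of a fold and the size of its jump by factors $1+O(|p|)$. Hence
$$\Lambda\lambda\le(1+C|p|)\,|\nabla u^+-\nabla u^-|^3. \tag{11}$$

Fix $\eta>0$. We use the rectifiability of $J$ and the theorems of Lusin and Egorov to choose finitely many disjoint compact sets $J_i\subset J$, each in a $C^1$ arc tangent to the folds, such that:

- their union $J'$ satisfies $|D^2u|(J\setminus J')<\eta$;
- on each $J_i$ the limiting rounded folds vary continuously, and the convergence of the rescalings is uniform.

After subdividing, and discarding a further small part, we may also assume that
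$$\max_{J_i}\Lambda\le(1+\eta)\min_{J_i}\Lambda,\qquad|\tau(x)-\tau(y)|\ge c_i|x-y|\quad(x,y\in J_i),$$
with $c_i>0$. The second property holds on small pieces by the uniform convergence and the positivity of $\lambda$.

Let $U_i=X_\varepsilon((J_i)_\varepsilon)$ and $L_i=v_\varepsilon(U_i)$. The set $L_i$ lies within $C\varepsilon$ of the compact set $\tau(J_i)$. By the area formula,
$$\limsup_{\varepsilon\to0}|L_i|\le\int_{J_i}\lambda\,d\mathcal H^1. \tag{12}$$

For $t\in L_i$, the lower Lipschitz bound on $\tau$ shows that $U_i\cap\{v_\varepsilon=t\}$ has diameter at most $C_i\varepsilon$. It is therefore contained in one arc $\Gamma_{i,t}$ of length $O(\varepsilon)$, which we take long enough to cross the whole fold. For small $\varepsilon$, arcs with different $i$ are disjoint.

The quantities $\delta$ and $g_a$ are invariant under rescaling. So for small $\varepsilon$ and all regular $t\in L_i$,
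$$\limsup_{h\to0}\sum_{a\in Y\cap\Gamma_{i,t}}\delta(a)g_a\le(1+\eta)\max_{J_i}\Lambda. \tag{13}$$
Otherwise, rescaling about a convergent sequence of points of $J_i$ would contradict Lemma 8.

*Step 4: integration over the levels.* Choose a regular value $t_\varepsilon$ of $v_\varepsilon$ with $t_\varepsilon\to t_0$, and put $K^\varepsilon=\{v_\varepsilon>t_\varepsilon\}$. For small $p$ and $\varepsilon$,
$$\{u>2t_0\}\subset K^\varepsilon\subset\{u>t_0/2\}\cap X_\varepsilon(Q). \tag{14}$$

Integrate (4) over a compact interval of regular values and let $h\to0$. Lemma 3(2) handles the endpoints, and (5) justifies the reverse Fatou lemma. On the arcs $\Gamma_{i,t}$ we use (13). By (5), the remaining points contribute at most
$$\frac C\varepsilon\int_{\{v_\varepsilon=t\}\setminus\bigcup U_i}\frac\delta r\,d\mathcal H^1 .$$
Sum over the intervals of regular values above $t_\varepsilon$, using Lemma 4 at the critical values. The coarea formula gives
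$$V(K^\varepsilon)\le(1+\eta)\sum_i|L_i|\max_{J_i}\Lambda+\frac C\varepsilon\int_{K^\varepsilon\setminus\bigcup U_i}\frac{1-r}r\,dx .$$

Change variables by $X_\varepsilon$ and apply Hölder's inequality. The last term is then at most
$$C\Big(\int_{Q\setminus J'_\varepsilon}b_\varepsilon\Big)^{1/3}\Big(\int_Qb_\varepsilon|\nabla u_\varepsilon-p|^{-3/2}\Big)^{2/3}.$$
By (10) and (c), its upper limit is at most $CC_p^{2/3}\eta^{1/3}$. Now use (11) and (12), and let $\eta\to0$:
$$\limsup_{\varepsilon\to0}V(K^\varepsilon)\le(1+C|p|)\,E(u;\Omega).$$

Finally let $p\to0$ and $t_0\to0$. Since $u>0$ in $\Omega$, (14) yields smooth domains $K^j\subset\Omega$ that eventually contain every compact subset of $\Omega$, and $\limsup_jV(K^j)\le E(u;\Omega)$. Then $d_{K^j}\to d_\Omega$ uniformly. For $U\Subset\Omega$, Lemmas 1 and 3(3) give
$$E(d_\Omega;U)\le\liminf_jE(d_{K^j};U)\le\liminf_jV(K^j)\le E(u;\Omega).$$
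Letting $U$ increase to $\Omega$ completes the proof. ∎

*Proof of Theorem 1.* Choose $a>\max|u|$ and set $\Omega'=\{\operatorname{dist}(\cdot,\Omega)<a\}$. Define $u'=a+u$ in $\Omega$ and $u'=a-\operatorname{dist}(\cdot,\Omega)$ outside $\Omega$.

The distance from a convex set is convex, and it is $C^1$ outside the closure of the set. By the trace condition, $\nabla u'$ does not jump across $\partial\Omega$. So $u'$ satisfies the hypotheses of Theorem 2 on $\Omega'$, and $E(u';\Omega')=E(u;\Omega)$.

Convexity also gives $d_{\Omega'}=a+d_\Omega$ in $\Omega$. Hence $E(d_\Omega;\Omega)\le E(d_{\Omega'};\Omega')\le E(u;\Omega)$. ∎

### 5.1 Two test cases

The following examples are modelled on those of [1] and [10]. They show that the hypotheses of Theorem 2 are needed.

**Example 1** (The exponent). Let $\Omega$ be the union of the two discs of radius $\sqrt{a^2+b^2}$ centred at $(\pm a,0)$. Let $u>0$ be the maximum of their distance functions. Then $u$ has a valley joining $(0,\pm b)$, while $d_\Omega$ has a ridge joining $(\pm a,0)$.

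With an exponent $q>0$ in place of $3$, the energy of $u$ is
$$2^{q+1}a\int_0^{b/a}(1+y^2)^{-q/2}\,dy .$$
The energy of $d_\Omega$ is obtained by exchanging $a$ and $b$. For $q=3$ both equal $16ab/\sqrt{a^2+b^2}$, so the minimizer in Theorem 2 need not be unique.

For $q\ne3$, the ratio of the second energy to the first tends to $\int_0^\infty(1+y^2)^{-q/2}dy\ne1$ as $b/a\to0$. After exchanging $a$ and $b$ if necessary, $u$ is strictly cheaper. Thus Theorem 2 holds for no other exponent.

**Example 2** (The sign). Let $\Omega$ be the union of $(-1,1)^2$ and the four open unit discs centred at $z_i=(\pm1,\pm1)$. Let $u=\max_i(1-|x-z_i|)$. It has the same boundary data as $d_\Omega$, but $u(0)<0$.

The four valleys of $u$ lie on the axes and have total energy $16\sqrt2$. The four ridges of $d_\Omega$ lie on the diagonals and have total energy $32$. So positivity cannot be dropped on nonconvex domains.

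## 6 Conclusions

We have shown that the distance function minimizes the Aviles–Giga fold energy on every bounded convex planar domain. Among positive solutions it does so on every bounded open set. The proof transports the Monge–Ampère measure of the cut locus to the boundary and compares the resulting first variation with the cost of a single fold.

Two questions are not settled here. We do not prove that the minimizer is unique on convex domains. Nor do we prove that minimizers of the diffuse Aviles–Giga functionals converge to $d_\Omega$, since finite-energy limits need not have $BV$ gradient [1]. Our proof uses the $BV$ hypothesis chiefly through (10).
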